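\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newcommand{\sym}{\mathrm{sym}^2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[$L^4$-norms beyond the Burgess exponent]{$L^4$-norms of newforms of prime level beyond the Burgess exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every $L^2$-normalized holomorphic Hecke newform $f$ of fixed even weight and prime level $q$ satisfies $\|f\|_4^4\ll q^{-13/16-\delta}$ for an absolute constant $\delta>0$. The reason is that few Maass forms of level $q$ have a central value approaching the Burgess bound, while $|f|^2$, if its norm is large, cannot be assembled from so few forms.
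\end{abstract}

\maketitle

\section{Introduction}

The $L^p$-norms of a cusp form measure how evenly it is spread over its modular curve. The $L^4$-norm has a special place among them, because Watson's formula \cite{wat} expresses it through central values of $L$-functions. Let $\mathcal{B}_k^{\mathrm{new}}(q)$ be the set of holomorphic Hecke newforms of weight $k$, level $q$ and trivial nebentypus, scaled so that $\|f\|_2=1$, where
\[
\|f\|_p^p=\int_{\Gamma_0(q)\backslash\mathbb{H}}|y^{k/2}f(z)|^p\,\frac{dx\,dy}{y^2}.
\]
Throughout, $q$ is prime, $\epsilon>0$ is arbitrarily small and may change from line to line, and implied constants may depend on $k$ and $\epsilon$. One expects that $\|f\|_4^4\ll q^{-1+\epsilon}$. Blomer \cite{blo} proved a bound of this strength on average over $f$. Its analogues for individual Maass forms were obtained by Ki \cite{ki} in the eigenvalue aspect and by Fischer \cite{fis} in the depth aspect.

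Much less is known for an individual form of prime level. Liu, Masri and Young \cite{lmy} obtained the exponent $-1/2$, which now also follows from the sup-norm bound of Khayutin, Nelson and Steiner \cite{kns}. Buttcane and Khan \cite{buk} proved, for $k$ large in terms of $\epsilon$, that
\begin{equation}\label{old}
\|f\|_4^4\ll q^{-1+\beta+\epsilon}
\end{equation}
if $L(\half,g)\ll q^{\beta+\epsilon}$ for all $g\in\mathcal{B}_{2k}^{\mathrm{new}}(q)$. Later progress has come from lowering $\beta$. Let $\theta=7/64$ be the Kim--Sarnak exponent \cite{ks}. Following work of K{\i}ral and Young \cite{ky}, Blomer and Khan \cite{blk} obtained $\beta=\frac14-\frac{1-2\theta}{24}=0.2174\ldots$, and Yang \cite{yan} extended this to number fields. For Maass forms, Blomer, Humphries, Khan and Milinovich \cite{bhkm} reached $\frac15+\frac{\theta}{15}=0.2072\ldots$. As explained in \cite{blk}, the limit of these methods is the Burgess exponent $\beta=3/16$, which they would give under the Ramanujan conjecture and with an optimal amplifier.

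We prove, unconditionally and in every weight, more than \eqref{old} would give with $\beta=3/16$.

\begin{theorem}\label{main}
There is an absolute constant $\delta>0$ such that for every even $k\ge2$, every prime $q$ and every $f\in\mathcal{B}_k^{\mathrm{new}}(q)$,
\[
\|f\|_4^4\ll_k q^{-13/16-\delta}.
\]
\end{theorem}

\noindent Here $13/16=0.8125$, while the two values of $\beta$ above correspond to $0.7825\ldots$ and $0.7927\ldots$. Our $\delta$ is very small and we have not computed it. We do not reach the expected exponent $-1$.

Two results lie behind Theorem \ref{main}. Put
\[
u(z)=\tfrac{\pi}{3}(q+1)\,y^k|f(z)|^2 ,
\]
and write $\|\cdot\|$, with no subscript, for the $L^2$-norm with respect to the hyperbolic \emph{probability} measure. Then $u$ has mean $1$ and $\|u\|^2\asymp q\|f\|_4^4$. Let $\mathcal{M}(q)$ be an orthonormal basis of real Hecke--Maass newforms of level $q$, with spectral parameters $t_g$. For $\G\subset\mathcal{M}(q)$, let $u_\G$ be the orthogonal projection of $u$ onto the span of $\G$.

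\begin{theorem}\label{spread}
There is an absolute constant $c>0$ with the following property. Let $\epsilon_0>0$, and let $q$ be large in terms of $k$ and $\epsilon_0$. If $\|u\|^2\ge q^{1/6}$ and $|\G|\le q^{c}$, then
\[
\|u-u_\G\|^2>q^{-\epsilon_0}\|u\|^2 .
\]
\end{theorem}

\begin{theorem}\label{large}
Let $0<\eta<1/100$. The number of $g\in\mathcal{M}(q)$ with $|t_g|\le\log q$ and $L(\half,g)\ge q^{3/16-\eta}$ is $O_\eta(q^{19\eta})$.
\end{theorem}

The main new point is Theorem \ref{spread}. In \cite{buk} it is $f^2$ that is expanded spectrally. We expand $|f|^2$, and exploit the fact that it is non-negative.

\subsection{Sketch}
Watson's formula gives
\[
|\langle u,g\rangle|^2\approx L(\half,g)\cdot q^{-1}L(\half,\sym f\times g).
\]
By the method of \cite{buk}, the second factors add up to $O(q^\epsilon)$. So if $\|u\|^2$ is nearly as large as $q^{3/16}$, almost all of it comes from the few forms counted in Theorem \ref{large}. Theorem \ref{spread} forbids this.

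Suppose that Theorem \ref{spread} fails. Since $\|u\|$ is large, $u$ lives on a small set. Since $u\ge0$, we have $\|T_pu\|\ge\|u\|$. The non-negative functions $T_pu$ all lie near one space of small dimension, so they overlap heavily. This has two consequences. First, an average $\T$ of Hecke operators hardly shrinks $u$. Second, a suitably normalized product
\[
u(p_1z)u(p_2z)\cdots u(p_jz)
\]
is a function of level $qp_1\cdots p_j$ of substantial norm. H\"older's inequality shows that $\T$ hardly shrinks this product either. For large $j$, the product is almost orthogonal to everything coming from level $q$. Hence there is a newform, of level divisible by some $p_i$, whose Hecke eigenvalues have a large mean. By the large sieve such forms are so rare that we can discard their ramified primes at the outset.

Theorem \ref{large} follows from the reciprocity formula of \cite{blk} by an argument of Hal\'asz--Montgomery type. To avoid any loss from $\theta$, we bound an eighth moment on average over the level, where \cite{bhkm} used a sixth moment.

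\section{Background}

\subsection{Cusp forms}
Give $X_N=\Gamma_0(N)\backslash\mathbb{H}$ its probability measure, and put $\iota(N)=[\Gamma_0(1):\Gamma_0(N)]$. For $(n,N)=1$ let
\[
T_n\psi(z)=n^{-1/2}\sum_{ad=n}\ \sum_{b\bmod d}\psi\Big(\frac{az+b}{d}\Big).
\]
These operators are self-adjoint and preserve non-negativity, and $T_p^2=T_{p^2}+1$. The norm of $T_p$ is at most $2p^{1/2}$, and at most $2p^\theta$ on functions of mean zero.

Let $N\ell$ be squarefree. For $d\mid\ell$, let $\mathsf{P}_d$ be the orthogonal projection of $L^2(X_{N\ell})$ onto $\{\psi(dz):\psi\in L^2(X_N)\}$. It averages over the fibres of the covering $z\mapsto dz$. For $d'\mid\ell$ we have
\begin{equation}\label{fibre}
\mathsf{P}_d\big(\psi(d'\,\cdot)\big)(z)=\frac{m^{1/2}}{\iota(m)}\,(T_m\psi)(dz),\qquad m=\frac{dd'}{(d,d')^2}.
\end{equation}
Let $\mathsf{P}$ be the projection onto the sum of these spaces. All Eisenstein series of squarefree level come from level one. So the kernel of $\mathsf{P}$ is spanned by cusp forms arising from newforms whose level is divisible by a prime factor of $\ell$.

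Suppose that $\ell$ has $j$ prime factors, all large in terms of $j$. By \eqref{fibre}, the images of the $\mathsf{P}_d$ are then pairwise almost orthogonal once the constants are removed. Therefore
\begin{equation}\label{oldproj}
\|\mathsf{P}\Psi\|^2\le2\sum_{d\mid\ell}\|\mathsf{P}_d\Psi\|^2 .
\end{equation}

\begin{lemma}\label{hecke}
For $2\le Y\le q^{1/3}$ and $\psi$ on $X_q$ with $\psi,\nabla\psi\in L^2$,
\[
\frac1Y\sum_{Y<p\le2Y}\big(\|T_p\psi\|^2+\|T_p^2\psi\|^2\big)\ll q^\epsilon\|\psi\|^2+Y^2|\langle\psi,1\rangle|^2+q^{-1}\|\nabla\psi\|^2 .
\]
\end{lemma}

\begin{proof}
Expand $\psi$ spectrally. A cusp form $g$ with $|t_g|\le q$ has $\sum_{p\le2Y}\lambda_g(p)^4\ll Yq^\epsilon$, by Li's bound \cite{li} for $L(1+\epsilon,\sym g\times\sym g)$. For Eisenstein series this is trivial. The part of $\psi$ with spectral parameter above $q$ has squared norm at most $q^{-2}\|\nabla\psi\|^2$. On that part, and on the constant, use $\|T_p\|\le2p^{1/2}$.
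\end{proof}

\begin{lemma}\label{mass}
The function $u$ has the following properties.
\begin{enumerate}
\item[(a)] $\|\nabla u\|^2=\frac k2\|u\|^2$.
\item[(b)] $\|u-u_{\mathcal{M}(q)}\|\ll q^\epsilon$.
\item[(c)] $T_mu(z)\ll m^{1/2+\epsilon}$ uniformly in $z$, for squarefree $m\ge q^8$ coprime to $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\Delta=y^2(\partial_x^2+\partial_y^2)$ we have $\Delta\log u=-k$ away from the zeros of $f$. Thus $u\Delta u-|\nabla u|^2=-ku^2$, and integration gives (a).

The function $u$ is invariant under the Fricke involution. By \cite{hl},
\[
u(z)=\rho\, y^k\Big|\sum_{n\ge1}\lambda_f(n)n^{\frac{k-1}2}e(nz)\Big|^2,\qquad \rho\ll q^\epsilon.
\]
For $y\ge1/2$, the sum of $e^{-2\pi ny/d}$ over the positive integers in a residue class modulo $d$ is $O(1)$. So orthogonality, Cauchy--Schwarz and Deligne's bound give
\begin{equation}\label{horo}
\frac1d\sum_{b\bmod d}u\Big(\frac{z+b}d\Big)\ll q^\epsilon\Big(\frac yd\Big)^k\sum_{n\ge1}n^{k-1+\epsilon}e^{-2\pi ny/d}\ll(qd)^\epsilon .
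\end{equation}
Take $N=1$ and $\ell=q$ in \eqref{oldproj}. By Fricke invariance $\|\mathsf{P}_qu\|=\|\mathsf{P}_1u\|$ and
\[
\mathsf{P}_1u(z)=\frac1{q+1}\Big(u(z)+\sum_{b\bmod q}u\Big(\frac{z+b}q\Big)\Big).
\]
Now \eqref{horo} gives (b).

In (c) we may assume, by Fricke invariance, that $y\ge\sqrt3/(2q)$. If $y\ge1$, the claim follows from \eqref{horo}. Otherwise the unit ball about $z$ maps to $X_q$ with bounded multiplicity. The Fourier expansion gives $\|u\|+\|\Delta u\|\ll q^{1+\epsilon}$. By Sobolev's inequality, $\psi=T_m(u-1)$ satisfies
\[
\psi(z)\ll q^{1/2}(\|\psi\|+\|\Delta\psi\|)\ll q^2m^{1/4}\le m^{1/2}.\qedhere
\]
\end{proof}

\subsection{$L$-functions}
Since $u$ is even, it is orthogonal to the odd Maass forms. Let $g\in\mathcal{M}(q)$ be even. The entire function $L(s,\sym f\times g)$ is the product of
\[
L^{(q)}(s,\sym f\times g)=\sum_{(nm,q)=1}\frac{A_f(n,m)\lambda_g(n)}{(nm^2)^s}
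\]
and $(1-\lambda_g(q)q^{-s})^{-1}(1-\lambda_g(q)q^{-s-1})^{-1}$. Here $A_f(n,m)\ll(nm)^\epsilon$ are the coefficients of $\sym f$, and $|\lambda_g(q)|=q^{-1/2}$. The function $q^{2s}G(s,t_g)L(s,\sym f\times g)$ is invariant under $s\mapsto1-s$, where
\[
G(s,t)=\prod_\pm\Gamma_{\mathbb{R}}(s+1\pm it)\,\Gamma_{\mathbb{C}}(s+k-1\pm it).
\]
Both $L(\half,g)$ and $L(\half,\sym f\times g)$ are non-negative \cite{guo,lap}. Watson's formula \cite[Theorem 3]{wat}, Stirling's formula and \cite{hl} give
\begin{equation}\label{watson}
|\langle u,g\rangle|^2\ll q^{-1+\epsilon}e^{-3|t_g|}L(\half,g)L(\half,\sym f\times g).
\end{equation}

We also need a large sieve inequality. By Thorner and Zaman \cite[Theorem 1.1]{tz}, together with the polynomial bound \cite{btz} for the size of the family, there is an absolute constant $A_0$ such that
\begin{equation}\label{sieve}
\sum_\pi\Big|\sum_{\substack{m\le Y\\(m,N_\pi)=1}}\beta_m\lambda_\pi(m)\Big|^2\ll Y^{1+\epsilon}\sum_m|\beta_m|^2\qquad(Y\ge X^{A_0}).
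\end{equation}
Here $\pi$ runs over the cuspidal representations of $PGL(2)$ or $PGL(3)$ over $\mathbb{Q}$ of analytic conductor at most $X$, and $N_\pi$ is the level. We use it in the manner of Linnik and of Duke and Kowalski \cite{dk}.

\begin{lemma}\label{biased}
For every $B\ge1$ there is $B'$ with the following property. Let $0<\kappa\le1/4$, let $Q$ be large, and let $\QQ$ be a set of primes in $(Q,2Q]$. Consider the Maass newforms $\pi$ of trivial nebentypus, or their cuspidal symmetric square lifts, which are unramified at $\QQ$ and have analytic conductor at most $Q^B$. At most $Q^{B'\kappa}$ of them satisfy $|\sum_{r\in\QQ}\lambda_\pi(r)|\ge Q^{1-\kappa}$.
\end{lemma}

\begin{proof}
Fix an integer $J\ge A_0B$. We have $(\sum_r\lambda_\pi(r)^2)^{1/2}\ll Q^{1/2+2\theta}=o(Q^{1-\kappa})$. So for each $\pi$ being counted, Newton's identities show that the sum of $\lambda_\pi(m)$ over the products $m$ of $J$ distinct primes from $\QQ$ has size $\gg Q^{J(1-\kappa)}$. By \eqref{sieve} there are $O(Q^{2J\kappa+\epsilon})$ such $\pi$. Take $B'=3J$.
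\end{proof}

\subsection{Trace formula}\label{sec:trace}
From now on $\pi$ runs over the holomorphic and Maass newforms of all levels $N_\pi$ and trivial nebentypus, and over the Eisenstein series $E_{\chi,t}$. For the latter, $t$ is real, $\chi$ is primitive modulo $r$, $N_\pi=r^2$ and $L(s,\pi)=L(s+it,\chi)L(s-it,\overline\chi)$. Let $\nu_\pi$ be the weight minus one if $\pi$ is holomorphic, and $2it_\pi$ otherwise. Put $\CC_\pi=N_\pi(1+|\nu_\pi|)^2$.

We write the Kuznetsov formula \cite[Theorem 16.5]{ik} in the orthonormal bases of \cite[Section 5]{bm} and \cite[Section 8]{you}:
\begin{equation}\label{kuz}
\sum_{\ell\mid c}\frac{S(m,n;c)}c\,\varphi\Big(\frac{4\pi\sqrt{mn}}c\Big)=\frac1{\iota(\ell)}\int\sum_{M:\,N_\pi M\mid\ell}\check\varphi(\nu_\pi)\lambda_{\pi,M}(m)\lambda_{\pi,M}(n)\,d\pi .
\end{equation}
The positive measure $d\pi$ does not depend on $\ell$. It gives a cusp form the mass $\CC_\pi^{o(1)}$, and has density $O(\CC_\pi^\epsilon)\,dt$ on the Eisenstein series. The real numbers $\lambda_{\pi,M}(n)$ do not depend on $\ell$ either. They satisfy $\lambda_{\pi,1}=\lambda_\pi$ and
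\begin{equation}\label{basis}
\lambda_{\pi,M}(n)=\sum_{d\mid(M,n)}x_\pi(M,d)\,d^{1/2}\lambda_\pi(n/d),\qquad x_\pi(M,d)\ll M^\epsilon(d/M)^{1/2-\theta},
\end{equation}
where $\theta$ may be replaced by $0$ for Eisenstein series. The transform $\check\varphi(\nu)$ is the integral of $\varphi(x)\,dx/x$ against $i^{\nu+1}J_\nu(x)$ for odd $\nu$, and against $i(J_{2it}(x)-J_{-2it}(x))/(2\sinh\pi t)$ for $\nu=2it$.

Take $\varphi_s(x)=x^sJ_7(x)$. By \cite[6.574.2]{gr} and the reflection formula, its transform is in both cases
\[
h_s(\nu)=\frac{2^s\,\Gamma(1-s)\sin(\pi s/2)}{2\pi}\prod_\pm\frac{\Gamma(\frac{7+s\pm\nu}2)}{\Gamma(\frac{9-s\pm\nu}2)} .
\]
For $\nu=7+2n$ with $n\ge1$, the quotient with the minus sign equals $\Gamma(n+\frac s2)/\Gamma(n+1-\frac s2)$. The function $h_s(\nu_\pi)$ is holomorphic for $-5\le\Re s\le1-\epsilon$, and there Stirling's formula gives
\begin{equation}\label{hbound}
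h_s(\nu_\pi)\ll(1+|s|)^{O(1)}(1+|\nu_\pi|)^{2\Re s-2}.
\end{equation}
Formula \eqref{kuz} applies to $\varphi_s$ for $-5<\Re s<-3$. By Weyl's law and analytic continuation it holds for $-5<\Re s<0$. At $s=0$ we have $h_0(7)=1/14$ and $h_0(\nu_\pi)=0$ otherwise. In this case \eqref{kuz} holds with $\delta_{m=n}/2\pi$ added on the left, being Petersson's formula in weight $8$.

The explicit formula shows that $-h_{-\epsilon}(\nu_\pi)\gg(1+|\nu_\pi|)^{-2-2\epsilon}$ unless $\nu_\pi=7$. So for a large constant $C=C(\epsilon)$ and all $\pi$,
\begin{equation}\label{hpos}
h(\nu_\pi):=Ch_0(\nu_\pi)-h_{-\epsilon}(\nu_\pi)\gg(1+|\nu_\pi|)^{-2-2\epsilon}.
\end{equation}
Using this weight and Weil's bound, we obtain for $m=1$, and for $m=q>\ell$,
\begin{equation}\label{meansq}
\int_{N_\pi\mid\ell}\frac{\lambda_\pi(m)^2}{(1+|\nu_\pi|)^{2+\epsilon}}\,d\pi\ll(m\ell)^\epsilon(\ell+m^{1/2}).
\end{equation}

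\section{Reduction of Theorem \ref{main}}

We deduce Theorem \ref{main} from Theorems \ref{spread} and \ref{large}. We need a Maass form version of \cite[Theorem 1.2]{buk}, valid in every weight. It is proved in Section \ref{sec:mean}.

\begin{lemma}\label{mean}
We have
\[
\sum_{\substack{g\in\mathcal{M}(q)\\ g\ \mathrm{even}}}e^{-2|t_g|}L(\half,\sym f\times g)\ll q^{1+\epsilon}.
\]
\end{lemma}

We may assume that $c<1/10$ in Theorem \ref{spread}. Let $\G$ be the set counted in Theorem \ref{large} with $\eta=c/20$, so that $|\G|\le q^c$ for large $q$. For $g\notin\G$ we have $e^{-|t_g|}L(\half,g)\ll q^{3/16-\eta}$; when $|t_g|>\log q$ this follows from convexity. By Lemma \ref{mass}(b), \eqref{watson} and Lemma \ref{mean},
\[
\|u-u_\G\|^2\ll q^{3/16-\eta+\epsilon}.
\]
Theorem \ref{spread} now shows that either $\|u\|^2<q^{1/6}$ or $\|u\|^2\ll q^{3/16-\eta+\epsilon}$. This proves Theorem \ref{main} with $\delta=c/21$.

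\section{Proof of Theorem \ref{spread}}

Put
\[
Q=q^{1/100},\qquad P=Q^2,\qquad V=q^{1/8},\qquad j=401 .
\]
Let $B'$ be given by Lemma \ref{biased} for $B=1300$, and set $\kappa=\min(1/4,1/B')$ and $c=\kappa/(300j)$. Write $u'=u-u_\G$, and suppose for a contradiction that $\|u'\|^2\le q^{-\epsilon_0}\|u\|^2$. By Lemma \ref{mass}(a), the gradients of $u_\G$ and $u'$ have norm $O(\|u\|)$.

\subsection{Two sets of primes}
By Lemma \ref{hecke}, all but a proportion $o(1)$ of the primes in $(Q,2Q]$, and of those in $(P,2P]$, satisfy
\begin{equation}\label{good}
\|T_pu_\G\|\le q^c\|u\| .
\end{equation}
Let $\QQ$ be the set of such primes in $(Q,2Q]$, and put
\[
\T=\frac1{|\QQ|}\sum_{r\in\QQ}T_r,\qquad\text{so that}\quad\|\T\|^2\ll Q .
\]
Call a Maass newform $g$ \emph{biased} if its level is at most $q^{10}$ and has no prime factor in $\QQ$, if $|t_g|\le q$, and if $|\sum_{r\in\QQ}\lambda_g(r)|\ge Q^{1-\kappa}$. By Lemma \ref{biased} there are at most $Q$ biased forms. Let $\PP$ be the set of primes in $(P,2P]$ which satisfy \eqref{good} and do not divide the level of any biased form. The last condition removes $O(Q)$ primes, so $|\PP|\gg P/\log P$.

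Define $\varrho=q^c\|u\|(\sum_{g\in\G}g^2)^{1/2}$. By \eqref{good} and Cauchy--Schwarz,
\begin{equation}\label{major}
|T_pu_\G|\le\varrho\quad(p\in\PP\cup\QQ),\qquad\|\varrho\|^2\le q^{3c}\|u\|^2 .
\end{equation}
Since $\langle u',1\rangle=1$ and $\|u\|^2\ge q^{1/6}$, Lemma \ref{hecke} also gives
\begin{equation}\label{small}
\frac1{|\PP|}\sum_{p\in\PP}\|T_pu'\|^2+\frac1{|\QQ|}\sum_{r\in\QQ}\|T_r^2u'\|^2=o(\|u\|^2).
\end{equation}

\subsection{Functions of higher level}
We view functions on each $X_N$ as functions on $\mathbb{X}=PGL_2(\mathbb{Q})\backslash PGL_2(\mathbb{A})$, with its probability measure. Let $K_p=PGL_2(\mathbb{Z}_p)$, and let $\Xi_p$ be the set of $p+1$ cosets in $K_p\,\mathrm{diag}(p,1)K_p/K_p$. For $\psi$ on $X_q$ and $\xi\in\Xi_p$, put $\psi_\xi(x)=\psi(x\xi)$. Then $T_p\psi=p^{-1/2}\sum_{\xi\in\Xi_p}\psi_\xi$. Right translations at primes of $\PP$ are unitary and commute with $\T$. We write $\E_\xi$ for the average over $\xi\in\Xi_p$ followed by the average over $p\in\PP$.

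Let $\phi=\max(u-V,0)$. As $u$ has mean $1$, the support of $\phi$ has measure at most $1/V$, and $\langle\phi,u\rangle\ge\|u\|^2-V$. Define non-negative functions $a_p$ and $a$ on $X_q$ by
\[
a_p^2=\frac1{p+1}\sum_{\xi\in\Xi_p}\phi_\xi^2,\qquad a^2=\frac1{|\PP|}\sum_{p\in\PP}a_p^2=\E_\xi\,\phi_\xi^2 .
\]
Then $\|a\|=\|\phi\|\le\|u\|$ and $\|\nabla a\|\le\|\nabla\phi\|\ll\|u\|$. The support of $a$ has measure $O(P^2/V)$, so $Q^2\langle a,1\rangle^2\ll\|u\|^2$. By Lemma \ref{hecke},
\begin{equation}\label{Ta}
\|\T a\|^2\ll q^\epsilon\|u\|^2 .
\end{equation}

For a product $\ell=p_1\cdots p_j$ of distinct primes of $\PP$, define on $X_{q\ell}$
\[
\Psi_\ell(z)=\frac{\phi(p_1z)\cdots\phi(p_jz)}{a(z)^{j-1}},
\]
with the value $0$ where $a$ vanishes. Let $\E_\ell$ denote $|\PP|^{-j}$ times the sum over ordered $j$-tuples of distinct primes of $\PP$. For any $\xi_i\in\Xi_{p_i}$, the function $\phi_{\xi_1}\cdots\phi_{\xi_j}/a^{j-1}$ is a right translate of $\Psi_\ell$ by an element of $\prod_iK_{p_i}$. These functions are coordinates of $v^{\otimes j}/|v|^{j-1}$, where $v=(\phi_\xi)_\xi$ and $|v|^2=\E_\xi\,\phi_\xi^2$. The map $v\mapsto v^{\otimes j}/|v|^{j-1}$ preserves norms and has Lipschitz constant $O(j)$. Hence
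\begin{equation}\label{psinorm}
\E_\ell\|\Psi_\ell\|^2\le\|u\|^2,\qquad\E_\ell\|\nabla\Psi_\ell\|^2\ll\|u\|^2 .
\end{equation}
We shall obtain incompatible bounds for
\[
I=\E_\ell\|\T\Psi_\ell\|^2 .
\]

\subsection{The lower bound}
For $\xi\in\Xi_p$, let $\phi^*_\xi$ equal $\phi_\xi$ where $a_p\le2\varrho$, and $0$ elsewhere. Since $0\le\phi\le u$, we have
\[
a_p\le T_pu\le\varrho+|T_pu'| .
\]
Thus $a_p\le2|T_pu'|$ wherever $a_p>2\varrho$, and \eqref{small} gives $\E_\xi\|\phi_\xi-\phi^*_\xi\|^2=o(\|u\|^2)$.

For $r\in\QQ$ we have $T_r^2u\ge u$, so \eqref{major} gives $T_r\varrho\ge T_r^2u_\G\ge u-T_r^2u'$. Averaging over $r$ and using \eqref{small}, we get $\T\varrho\ge u-e$ with $\|e\|=o(\|u\|)$. Therefore
\[
\E_\xi\langle\T\phi^*_\xi,\varrho_\xi\rangle=\E_\xi\langle\phi^*_\xi,(\T\varrho)_\xi\rangle\ge\E_\xi\langle\phi^*_\xi,u_\xi-e_\xi\rangle\ge(1-o(1))\|u\|^2 .
\]
By Cauchy--Schwarz and \eqref{major},
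\begin{equation}\label{energy}
\E_\xi\|\T\phi^*_\xi\|^2\gg q^{-3c}\|u\|^2 .
\end{equation}

The operator $\T$ is a positive combination of translations. So there is a positive measure $\omega$ on $\mathbb{X}\times\mathbb{X}$ such that $\|\T\psi\|^2=\int\psi(x)\psi(x')\,d\omega$ for all real $\psi$ that are unramified at $\QQ$. Put
\[
s_p(x,x')=\frac1{|\PP|(p+1)}\sum_{\xi\in\Xi_p}\phi^*_\xi(x)\phi^*_\xi(x'),\qquad s=\max\Big(0,\ \sum_{p\in\PP}s_p-j\max_{p\in\PP}s_p\Big).
\]
By Cauchy--Schwarz, $0\le s_p\le4\varrho(x)\varrho(x')/|\PP|$. Hence \eqref{energy} and \eqref{major} give
\begin{equation}\label{ints}
\int s\,d\omega\ge\E_\xi\|\T\phi^*_\xi\|^2-\frac{4j}{|\PP|}\|\T\varrho\|^2\gg q^{-3c}\|u\|^2,
\end{equation}
because the subtracted term is $O(q^{3c}Q^{-1}\|u\|^2\log q)$.

Summing over one prime at a time shows that the sum of $s_{p_1}\cdots s_{p_j}$ over distinct primes is at least $s^j$. Since $\phi_\xi\ge\phi_\xi^*\ge0$, it follows that
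\[
I\ge\int\frac{s(x,x')^j}{(a(x)a(x'))^{j-1}}\,d\omega\ge\frac{(\int s\,d\omega)^j}{\|\T a\|^{2(j-1)}} .
\]
The second step is H\"older's inequality; note that $s=0$ where $a(x)a(x')=0$. By \eqref{Ta} and \eqref{ints},
\begin{equation}\label{lower}
I\gg q^{-3jc-\epsilon}\|u\|^2=Q^{-\kappa}q^{-\epsilon}\|u\|^2 .
\end{equation}

\subsection{The upper bound}
Use the projections $\mathsf{P}$ and $\mathsf{P}_d$ with $N=q$. The function $\Psi_\ell-\mathsf{P}\Psi_\ell$ involves only newforms whose level divides $q\ell\le q^{10}$ and has a prime factor in $\PP$. None of them is biased. So those with $|t_g|\le q$ have $\T$-eigenvalue $O(Q^{-\kappa}\log q)$. The others have total squared norm at most $q^{-2}\|\nabla\Psi_\ell\|^2$. By \eqref{psinorm} and \eqref{oldproj},
\begin{equation}\label{split}
I\ll Q^{-2\kappa}q^\epsilon\|u\|^2+Q\,\E_\ell\sum_{d\mid\ell}\|\mathsf{P}_d\Psi_\ell\|^2 .
\end{equation}

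Suppose first that $d\ne\ell$, say $p_1\nmid d$. Then $\mathsf{P}_d$ factors through the projection onto $L^2(X_{q\ell/p_1})$. That projection replaces the factor $\phi(p_1z)$ of $\Psi_\ell$ by $p_1^{1/2}(p_1+1)^{-1}T_{p_1}\phi(z)$. Thus
\[
\|\mathsf{P}_d\Psi_\ell\|^2\le\frac1{p_1}\int_{X_q}(T_{p_1}\phi)^2\prod_{i=2}^j\frac{a_{p_i}^2}{a^2}.
\]
On averaging over $p_2,\dots,p_j$, the product contributes at most $1$. As $\langle\phi,1\rangle\le1$, what remains is
\[
p_1^{-1}\|T_{p_1}\phi\|^2\ll P^{2\theta-1}\|u\|^2+1\ll Q^{-3/2}\|u\|^2 .
\]

Now let $d=\ell$. The function $\Psi_\ell$ is supported where $u(p_1z)>V$. Cauchy--Schwarz on each fibre gives
\[
(\mathsf{P}_\ell\Psi_\ell)^2\le V^{-1}\,\mathsf{P}_\ell\big(u(p_1\,\cdot)\big)\,\mathsf{P}_\ell(\Psi_\ell^2).
\]
Since $\ell/p_1\ge P^{400}=q^8$, formula \eqref{fibre} and Lemma \ref{mass}(c) show that $\mathsf{P}_\ell(u(p_1\,\cdot))\ll q^\epsilon$ everywhere. Hence $\E_\ell\|\mathsf{P}_\ell\Psi_\ell\|^2\ll q^\epsilon V^{-1}\|u\|^2$.

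Inserting these bounds in \eqref{split}, and recalling that $\kappa\le1/4$, we find that $I\ll Q^{-2\kappa}q^\epsilon\|u\|^2$. This contradicts \eqref{lower} for large $q$, and Theorem \ref{spread} follows.

\section{Proof of Theorem \ref{large}}

We use the following estimate, proved in Section \ref{sec:eighth}.

\begin{lemma}\label{eighth}
For $X\ge1$ we have $\int_{\CC_\pi\le X}|L(\half,\pi)|^8\,d\pi\ll X^{2+\epsilon}$.
\end{lemma}

For $n<q$, put
\[
D(n)=\int_{N_\pi\mid n}|L(\half,\pi)|^4\,\frac{1+|\lambda_\pi(q)|}{(1+|\nu_\pi|)^{14}}\,d\pi .
\]
By Cauchy--Schwarz, \eqref{meansq} and Lemma \ref{eighth}, for $q^{1/2}\le Y<q$ we have
\begin{equation}\label{Dsq}
\sum_{n\le Y}D(n)^2\ll q^\epsilon Y\int_{N_\pi\le Y}\frac Y{N_\pi}\,\frac{|L(\half,\pi)|^8}{(1+|\nu_\pi|)^{14}}\,d\pi\ll q^\epsilon Y^3 .
\end{equation}

We apply the reciprocity formula \cite[Theorem 1]{blk} at the central point, with the minimal Eisenstein series on $GL(3)$. We take the everywhere positive test function $h_{\mathrm{pos}}$ of \cite[Lemma 8]{blk}, which on Maass forms is at least a fixed negative power of $2+|t_g|$. For each holomorphic or Maass newform $g$ of level $q$, put
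\[
W_g=h_{\mathrm{pos}}(g)\,\frac{L(\half,g)^4}{L(1,\sym g)}\ge0 .
\]
For $n<q$ the formula gives
\[
\frac1{q\sqrt n}\sum_gW_g\sum_{ab=n}\frac{\mu(a)}{\sqrt a}\lambda_g(b)\ll q^\epsilon\Big(\frac1n+\frac{D(n)}{n\sqrt q}\Big).
\]
Here the first term on the right bounds the main term, as well as the level one and Eisenstein contributions at level $q$. The second bounds the dual moment of level $n$ trivially. The local factors are $O(q^\epsilon)$ by \cite[Lemma 1]{blk}. M\"obius inversion yields
\begin{equation}\label{twisted}
\sum_gW_g\lambda_g(n)\ll q^\epsilon n^{-1/2}\big(q+q^{1/2}D(n)\big).
\end{equation}

Let $A=q^{1/4+5\eta}$, let $\mathcal{L}$ be the set of primes in $(A,2A]$, and consider the column vectors $v_g=(\lambda_g(l))_{l\in\mathcal{L}}$. If $|v_g|^2<|\mathcal{L}|/2$, then $|\sum_l\lambda_g(l^2)|>|\mathcal{L}|/2$. The forms in $\mathcal{M}(q)$ are not dihedral and are not twists of one another, so their symmetric squares are cuspidal and distinct \cite[Theorem 4.1.2]{ram}. By Lemma \ref{biased}, this case accounts for $O(q^\epsilon)$ of the forms in Theorem \ref{large}.

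Let $\G$ be the set of the remaining ones. For $g\in\G$ we have
\[
w_g:=W_g|v_g|^2\gg q^{3/4-4\eta-\epsilon}A=q^{1+\eta-\epsilon}.
\]
Put $K=\sum_gW_gv_gv_g^{T}$, and let $K_\G$ be the same sum restricted to $\G$. By the Hecke relations and \eqref{twisted}, we can write $K=K_0+K_1$ with entries
\[
K_0(l,l')\ll q^{1+\epsilon}(\delta_{l=l'}+A^{-1}),\qquad K_1(l,l')\ll q^{1/2+\epsilon}A^{-1}D(ll').
\]
The operator norm of $K_0$ is $O(q^{1+\epsilon})$. By \eqref{Dsq}, the Hilbert--Schmidt norm of $K_1$ is $O(q^{1/2+\epsilon}A^2)$. Both $K_\G$ and $K-K_\G$ are positive semidefinite, so
\[
\tr K_\G^2\le\tr(K_\G K)\ll q^{1+\epsilon}\sum_{g\in\G}w_g+q^{1/2+\epsilon}A^2(\tr K_\G^2)^{1/2}.
\]
Also $\tr K_\G^2\ge\sum_{g\in\G}w_g^2$, so the first term on the right can be absorbed on the left. We conclude that
\[
|\G|\,q^{2+2\eta-\epsilon}\ll\tr K_\G^2\ll q^{1+\epsilon}A^4=q^{2+20\eta+\epsilon}.
\]
This proves Theorem \ref{large}.

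\section{Proof of Lemma \ref{mean}}\label{sec:mean}

The arithmetic here is that of \cite[Section 5]{buk}. The large weight assumed there is replaced by a test function with many zeros.

\subsection{Dirichlet characters}
For integers $c,m\ge1$ with $(m,q)=1$, let
\[
Z^\pm_{c,m}(z)=\sum_{(n,q)=1}A_f(n,m)S(\pm n,1;cq)\,n^{-z}.
\]
We claim that if $q\nmid c$, this continues holomorphically to $\Re z>0$, with
\begin{equation}\label{Z}
Z^\pm_{c,m}(z)\ll q^{2+\epsilon}(cm)^5(1+|z|)^2\qquad(\epsilon\le\Re z\le2).
\end{equation}

Let $\psi$ be a primitive character modulo $r$, and let $(ar,q)=1$. Expanding the Kloosterman sum in characters gives
\begin{align*}
Y_\psi(z;a)&:=\sum_{(n,q)=1}\frac{A_f(n,1)\psi(n)S(an,1;q)}{n^{z}}\\
&\phantom{:}=\frac1{q-1}\sum_{\chi\bmod q}\tau(\overline\chi)^2\chi(a)L^{(q)}(z,\sym f\times\chi\psi).
\end{align*}
This is entire, as $f$ is not dihedral. Consider the line $\Re z=-\epsilon$. There the trivial character contributes $O(q^\epsilon r^2(1+|z|)^2)$, by the functional equation. The component of $\sym f$ at $q$ is Steinberg. So for non-trivial $\chi$ the Euler factor at $q$ is $1$, and
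\[
L(z,\sym f\times\chi\psi)=\gamma(z)(qr)^{-3z}\tau(\chi\psi)^3L(1-z,\sym f\times\overline{\chi\psi}),
\]
where $\gamma(z)\ll(1+|z|)^2$ depends only on $k$ and $\chi\psi(-1)$. We have $\tau(\chi\psi)=\chi(r)\psi(q)\tau(\chi)\tau(\psi)$. Open the dual series and sum over the non-trivial $\chi$ of a given parity. The resulting character sums are
\[
\sum_\chi\tau(\overline\chi)^2\tau(\chi)^3\chi(ar^3\overline n)=q^2\sum_\chi\tau(\chi)\chi(ar^3\overline n)\ll q^3 .
\]
Hence $Y_\psi(z;a)\ll q^{2+\epsilon}r^2(1+|z|)^2$ on $\Re z=-\epsilon$. By Phragm\'en--Lindel\"of this holds for $-\epsilon\le\Re z\le2$.

In $Z^\pm_{c,m}$, write $n=n_1n_2$ with $n_1\mid(cm)^\infty$ and $(n_2,cm)=1$, and factor
\[
S(\pm n,1;cq)=S(\pm\overline c^2n,1;q)\,S(\pm\overline q^2n,1;c).
\]
Expand the last factor, as a function of $n_2$, in characters modulo $cm$. The coefficients have size at most $c$. Removing the Euler factors at the primes dividing $cm$, we can write each $n_2$-sum as
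\[
\sum_{d\mid(cm)^3}\beta_d\,d^{-z}\,Y_\psi(z;\pm\overline c^2n_1d),\qquad\beta_d\ll d^\epsilon,
\]
with $\psi$ primitive of modulus dividing $cm$. Finally, $\sum_{n_1}|A_f(n_1,m)|n_1^{-\epsilon}\ll(cm)^\epsilon$. This proves \eqref{Z}.

\subsection{Summation}
Put $F_s(t)=\cosh(\pi t)G(\half+s,t)$, so that $F_0(t_g)\gg e^{-1.9|t_g|}$. For even $g$, the functional equation gives
\begin{equation}\label{afe}
F_0(t_g)L(\half,\sym f\times g)=\frac1{\pi i}\int_{(10)}q^{2s}F_s(t_g)L(\half+s,\sym f\times g)\,e^{s^2}\frac{ds}s .
\end{equation}
On $\Re s=\epsilon$, the Euler factor at $q$ is $1+O(q^{-1})$, and convexity bounds the $L$-function by $q^{1+\epsilon}(2+|s|+|t_g|)^{O(1)}$. So we may replace $L$ by $L^{(q)}$ on the right of \eqref{afe}, with an error $O(q^\epsilon e^{-|t_g|})$. Call the resulting integral $\mathcal{I}(g)$. By non-negativity of the central values, it suffices to show that $q^{-1}\int\mathcal{I}(\pi)\,d\pi\ll q^\epsilon$, where $\pi$ runs over the even Maass newforms of level $q$.

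We open the Dirichlet series and apply the Kuznetsov formula for the even spectrum \cite[Section 3]{ci}. For $(n,q)=1$ it reads
\begin{multline*}
\frac1{q+1}\int_{\mathrm{even}}\ \sum_{M:\,N_\pi M\mid q}F_s(t_\pi)\,x_\pi(M,1)^2\lambda_\pi(n)\,d\pi\\
=c_0\,\delta_{n=1}\int_{\mathbb{R}}F_s(t)\,t\tanh(\pi t)\,dt+\sum_\pm\sum_{c\ge1}\frac{S(\pm n,1;cq)}{cq}H^\pm_s\Big(\frac{4\pi\sqrt n}{cq}\Big).
\end{multline*}
Here $c_0$ is absolute. Up to absolute constants, $H^+_s(x)$ and $H_s^-(x)$ are the integrals over $\mathbb{R}$ of $G(\half+s,t)\,t\,dt$ against $J_{2it}(x)$ and $I_{2it}(x)$ respectively.

The level one cusp forms and Eisenstein series contribute $O(q^\epsilon)$, as we see by moving $s$ to $\Re s=\half+\epsilon$. The diagonal term contributes $O(q^\epsilon)$, by moving to $\Re s=\epsilon$.

For the remaining terms we stay on $\Re s=10$, where $G(\half+s,t)$ is holomorphic in $|\Im t|\le11$. We have
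\[
\frac{d^i}{dx^i}H_s^\pm(x)\ll e^{O(|s|)}\min(x^{22-i},1)\qquad(0\le i\le4).
\]
For $x\le1$ this follows on moving $t$ to $\Im t=-11$ and using the power series. For $x\ge1$ it follows from the standard bounds for $J_{2it}$ and $K_{2it}$, after symmetrizing in $t$. The Mellin transform $\widetilde H_s^\pm(w)$ is therefore holomorphic and $O(e^{O(|s|)}|w|^{-4})$ for $-21\le\Re w\le-17$. Up to a constant factor, the off-diagonal contribution is
\begin{multline*}
\sum_\pm\int_{(10)}q^{2s}e^{s^2}\sum_{(m,q)=1}\sum_{c\ge1}\frac{1}{m^{1+2s}cq}\\
\times\int_{(-17)}\widetilde H^\pm_s(w)\Big(\frac{cq}{4\pi}\Big)^wZ^\pm_{c,m}\Big(\frac12+s+\frac w2\Big)\,dw\,\frac{ds}s .
\end{multline*}
The terms with $q\mid c$ are trivially $\ll q^3\sum_{c\ge q}c^{-17}\ll1$. In the others, move $w$ to $\Re w=-21+2\epsilon$ and use \eqref{Z}. They contribute
\[
\ll q^{20}\sum_{c,m}m^{-21}(cq)^{-22+2\epsilon}\,q^{2+\epsilon}(cm)^5\ll q^\epsilon .
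\]
This proves Lemma \ref{mean}.

\section{Proof of Lemma \ref{eighth}}\label{sec:eighth}

Interchanging the level and the modulus of the Kloosterman sums is an idea of Deshouillers and Iwaniec \cite[Section 8]{di}. It was used for the sixth moment in \cite{bhkm}, from which we also take the matching of the two Eisenstein contributions. We combine it with an induction in which the family is enlarged so as to shorten the dual sum, as in Heath-Brown's quadratic large sieve \cite{hb}.

Let $\mathbf{H}(\alpha)$ be the statement that for every $\epsilon>0$,
\[
\int_{\CC_\pi\le X}|L(w,\pi)|^8\,d\pi\ll X^{1+\alpha+\epsilon}|w|^{O(1)}\qquad(X\ge1,\ \half\le\Re w\le\tfrac34).
\]
Exponents written $O(1)$ may depend on $\alpha$ and $\epsilon$.

The Eisenstein series satisfy this bound with $\alpha=1$. Indeed, consider the $E_{\chi,t}$ with $r\asymp R$ and $|t|\le T=X^{1/2}/R$. By convexity, the eighth power of one Dirichlet factor is $O((RT|w|)^{2+\epsilon})$. By the hybrid large sieve \cite{gal}, the eighth moment of the other factor obeys the same bound.

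Convexity and \eqref{meansq} now give $\mathbf{H}(3)$. We shall prove that
\begin{equation}\label{step}
\mathbf{H}(\alpha)\ \Longrightarrow\ \mathbf{H}\Big(\frac{2\alpha}{1+\alpha}\Big)\qquad(1\le\alpha\le3).
\end{equation}
The iterates tend to $1$, so this gives the lemma. By Phragm\'en--Lindel\"of, applied to the vector $(L(w,\pi)^4)_\pi$, it is enough to treat cusp forms on the line $\Re w=\half$.

\subsection{Dirichlet polynomials}
Let $b(n)=d_4(n)$ if all prime factors of $n$ exceed a large absolute constant, and $b(n)=0$ otherwise. The quotient of $\sum_id_4(p^i)\lambda_\pi(p^i)p^{-iw}$ by $L_p(w,\pi)^4$ equals $1$ if $p\mid N_\pi$, and otherwise equals
\[
1-6p^{-2w}+4\lambda_\pi(p)p^{-3w}-\lambda_\pi(p^2)p^{-4w}.
\]
Since $\theta<1/4$, it follows that
\begin{equation}\label{euler}
\sum_nb(dn)\lambda_\pi(n)n^{-w}=L(w,\pi)^4E_{\pi,d}(w).
\end{equation}
Here $E_{\pi,d}$ is holomorphic for $\Re w\ge\half+\epsilon$, where $E_{\pi,d}\ll d^\epsilon$ and $E_{\pi,1}^{-1}\ll1$.

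Let $W$ be the bump function of a smooth dyadic partition of unity. For $N\ge1$ and $w_0=\half+\epsilon+iv$, put
\[
A_{\pi,M}(s)=\sum_nb(n)\lambda_{\pi,M}(n)\,n^{-w_0-s}\,W(n/N).
\]
We claim that $\mathbf{H}(\alpha)$ implies, for every $Q\ge1$,
\begin{equation}\label{claim}
\int_{\substack{\pi\ \mathrm{cuspidal}\\ N_\pi\le Q}}\frac{h(\nu_\pi)}{N_\pi}|A_{\pi,1}(0)|^2\,d\pi\ll(NQ)^\epsilon|w_0|^{O(1)}\big(Q+(N/Q)^\alpha\big).
\end{equation}

This suffices. Let $w=\half+i\tau$, $\CC_\pi\le X$ and $Y=X(1+|\tau|)^2$. By the functional equation,
\[
|L(w,\pi)|^4\ll\Big|\int_{(2)}L(w+z,\pi)^4\,\frac{\gamma_\pi(w+z)^4}{\gamma_\pi(w)^4}\,e^{z^2}\frac{dz}z\Big|,
\]
where $\gamma_\pi(w)$ is $N_\pi^{w/2}$ times the gamma factor. The quotient is $O(Y^{2\Re z}e^{O(|z|)})$. Insert \eqref{euler} with $d=1$ and split the sum dyadically. Move $z$ far to the right if $N>Y^{2+\epsilon}$, and to $\Re z=\epsilon$ otherwise. This gives
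\[
|L(w,\pi)|^8\ll1+Y^\epsilon\sum_{\substack{N\le Y^{2+\epsilon}\\ \mathrm{dyadic}}}\int_{\mathbb{R}}|A_{\pi,1}(0)|^2e^{-|v-\tau|}\,dv .
\]
Now \eqref{step} follows from \eqref{hpos} and \eqref{claim} with $Q=X^{2\alpha/(1+\alpha)}\ge X$.

While proving \eqref{claim}, we write $\lesssim$ for a bound that holds up to a factor $(NQ)^\epsilon|w_0|^{O(1)}$. By \eqref{basis} and \eqref{euler},
\[
A_{\pi,M}(s)=\sum_{d\mid M}\frac{x_\pi(M,d)}{2\pi i}\int_{(2)}d^{1/2-w}L(w,\pi)^4E_{\pi,d}(w)\widetilde W(w-w_0-s)N^{w-w_0-s}\,dw .
\]
Move to $\Re w=\half+\epsilon$, and write $A_{\pi,M}=A^\flat_{\pi,M}+R_{\pi,M}$ for the new integral and the residues. Both terms are entire in $s$. For any $B$ we have
\begin{equation}\label{flat}
|A^\flat_{\pi,M}(s)|^2\ll_BM^{\epsilon/2}N^{-2\Re s}\int_{\mathbb{R}}\frac{|L(w_0+i\Im s+iy,\pi)|^8}{(1+|y|)^B}\,dy .
\end{equation}
The residues vanish unless $\pi=E_{1,t}$. In that case we integrate at distance $\epsilon$ from the poles $w=1\pm it$ and use \eqref{basis} with $\theta=0$, obtaining
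\begin{equation}\label{res}
R_{\pi,M}(s)\ll N^{1/2-\Re s}M^{-1/2+O(\epsilon)}(1+|t|)^{-100}(|s|+|w_0|)^{O(1)} .
\end{equation}

\subsection{Switching the level}
Let $U\ge0$ be smooth, supported in $[1/2,3]$ and equal to $1$ on $[1,2]$. Consider
\[
\mathcal{S}=\sum_\ell\frac{U(\ell/Q)}{\iota(\ell)}\int\sum_{M:\,N_\pi M\mid\ell}h(\nu_\pi)|A_{\pi,M}(0)|^2\,d\pi .
\]
The left side of \eqref{claim} is $O(Q^\epsilon)$ times the cuspidal part of $\mathcal{S}$.

Apply \eqref{kuz} at each level $\ell$. The diagonal contributes $O(Q)$. The other terms have moduli $c\ell$ and test function $C\varphi_0-\varphi_{-\epsilon}$, evaluated at $x=4\pi\sqrt{mn}/(c\ell)$. Write
\[
U\Big(\frac\ell Q\Big)=\frac1{2\pi i}\int_{(-4)}\widetilde U(s)\Big(\frac{Qcx}{4\pi\sqrt{mn}}\Big)^s ds,
\]
and apply \eqref{kuz} at level $c$ to the sum over $\ell$. With
\[
H_s=Ch_s-h_{s-\epsilon},\qquad\zeta_r(s)=\sum_{\ell\equiv0\bmod r}\frac1{\iota(\ell)\ell^s},
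\]
we obtain the absolutely convergent expression
\begin{multline}\label{dual}
\mathcal{S}=O(Q)+\frac1{2\pi i}\int\sum_{M\ge1}\int_{(-4)}\widetilde U(s)\Big(\frac Q{4\pi}\Big)^s\zeta_{N_\pi M}(-s)H_s(\nu_\pi)\\
\times A_{\pi,M}(s/2)\,\overline{A_{\pi,M}(\overline s/2)}\,ds\,d\pi .
\end{multline}

Substitute $A=A^\flat+R$. Consider first the product of the two terms $A^\flat$, on a line $\Re s=-\sigma$ with $\epsilon\le\sigma\le4$. By \eqref{hbound} and \eqref{flat}, the pair $(\pi,M)$ contributes at most a constant times
\[
\frac{M^{\epsilon/2}}{M\CC_\pi}\Big(\frac N{QM\CC_\pi}\Big)^\sigma\int_{\mathbb{R}}\frac{|L(w_0+iy,\pi)|^8}{(1+|y|)^B}\,dy .
\]
Take $\sigma=\epsilon$ if $\CC_\pi\le1+N/Q$, and $\sigma=4>\alpha$ otherwise. By $\mathbf{H}(\alpha)$, the total is $\lesssim(1+N/Q)^\alpha$.

For the cross terms take $\sigma=\epsilon$. By \eqref{flat}, \eqref{res} and convexity for the zeta function, they are $\lesssim N^{1/2}\le Q+N/Q$. The same bound holds for the cross terms in the definition of $\mathcal{S}$.

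\subsection{The polar terms}
It remains to compare the products of two residues on the two sides of \eqref{dual}. We have
\[
\zeta_M(s)=\frac{\zeta(1+s)}{\iota(M)M^s}\prod_{p\nmid M}\Big(1-\frac1{(p+1)p^{1+s}}\Big).
\]
In $\Re s>-1$ the only singularity is a simple pole at $0$, with residue $r_M$, say. On any other vertical line there, $\zeta_M(s)\ll M^{-1-\Re s}(1+|s|)$. Put
\[
\mathcal{R}=\widetilde U(0)\sum_Mr_M\int h(\nu_\pi)|R_{\pi,M}(0)|^2\,d\pi ,
\]
and let $\epsilon'$ be a large fixed multiple of $\epsilon$.

In the definition of $\mathcal{S}$, the term $|R_{\pi,M}(0)|^2$ has the weight
\[
\frac1{2\pi i}\int_{(1)}\widetilde U(s)Q^s\zeta_M(s)\,ds .
\]
Move to $\Re s=-1+\epsilon'$. By \eqref{res}, these terms add up to $\mathcal{R}$, with an error $\lesssim N/Q$.

In \eqref{dual}, move the product of the two residues to $\Re s=1-\epsilon'$, which \eqref{hbound} permits. The function $\zeta_M(-s)$ has residue $-r_M$ at $0$, and $H_0=h$. So this shift to the right also produces $\mathcal{R}$. By \eqref{res}, the new integral is $\lesssim Q$.

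Thus $\mathcal{R}$ cancels. What remains of the Eisenstein part of $\mathcal{S}$ consists of terms $|A^\flat_{\pi,M}(0)|^2$ with positive weights, and can be dropped. The cuspidal part of $\mathcal{S}$ is therefore $\lesssim Q+(N/Q)^\alpha$. This proves \eqref{claim}, and with it Lemma \ref{eighth}.

\end{document}
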